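# The sharp condition for interior gradient bounds in elliptic systems with Uhlenbeck structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\int g(|Du|)\,dx$ for vector-valued $u$ and an arbitrary convex function $g$. For linear growth, we prove that all local minimizers are locally Lipschitz if and only if $\int^\infty\sqrt{g'(\infty)-g'(t)}\,dt=\infty$. If this integral converges, some minimizer has a jump. In particular, vector-valued $BV$ minimizers of $\int\sqrt{1+|Du|^2}$ are analytic and satisfy the Bombieri–De Giorgi–Miranda estimate. For superlinear growth, every finite-energy solution of the Euler–Lagrange system is locally Lipschitz, with no further hypothesis on $g$. The corresponding statement for minimizers is false.

## 1. Introduction

Let $n\ge2$, $N\ge1$, and let $\Omega\subset\mathbb R^n$ be open. Throughout, $g:[0,\infty)\to[0,\infty)$ is convex, $g(0)=0$ and $g\not\equiv0$. We write $g'$ for the mean of the one-sided derivatives, and $g'(\infty)\in(0,\infty]$ for its limit. Put $f(\xi)=g(|\xi|)$, with the Euclidean norm on $\mathbb R^{N\times n}$. For $u\in BV_{\rm loc}(\Omega;\mathbb R^N)$ let
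$$\mathcal F(u,A)=\int_A g(|\nabla u|)\,dx+g'(\infty)\,|D^su|(A).$$

We call $u$ a *local minimizer* if, for every open $A\Subset\Omega$, $\mathcal F(u,A)$ is finite and is not decreased by perturbations compactly supported in $A$. We call $u\in W^{1,1}_{\rm loc}$ a *finite-energy solution* if there is $\sigma\in L^1_{\rm loc}$ with
$$\sigma\in\partial f(Du)\ \text{a.e.},\qquad \operatorname{div}\sigma=0,\qquad \sigma\cdot Du\in L^1_{\rm loc}.$$

The question is for which $g$ these maps have locally bounded gradient. The answer is given by the condition
$$\int_0^\infty\sqrt{g'(\infty)-g'(t)}\;dt=\infty, \tag{$\star$}$$
which holds automatically when $g'(\infty)=\infty$.

**Theorem 1.** *Assume $(\star)$. Then $u$ is locally Lipschitz in each of the following cases.*

* **(a)** *$g'(\infty)<\infty$ and $u$ is a local minimizer.*
* **(b)** *$g'(\infty)=\infty$ and $u$ is a finite-energy solution. This covers every local minimizer with $g(\lambda|Du|)\in L^1_{\rm loc}$ for some $\lambda>1$.*
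* **(c)** *$g'(\infty)=\infty$, $u$ is a local minimizer, and $tg'(t)\le K(1+g(t))^q$ for all $t>0$, for some $K$ and some $1\le q<\frac n{n-1}$.*

**Corollary 2.** *Every local minimizer $u\in BV_{\rm loc}(\Omega;\mathbb R^N)$ of $\int\sqrt{1+|Du|^2}$ is real analytic. If $B_R(x_0)\Subset\Omega$, then*
$$|Du(x_0)|\le\exp\Big(C(n)\Big(1+\frac{\operatorname{osc}_{B_R(x_0)}u}{R}\Big)\Big).$$

**Theorem 3.** *If $(\star)$ fails, then for all $n\ge2$ and $N\ge1$ there is a local minimizer whose jump set has positive $\mathcal H^{n-1}$ measure.*

Thus, for linear growth, $(\star)$ is equivalent both to Lipschitz regularity and to $W^{1,1}$ regularity of all local minimizers. For example, if $g'(t)=1-t^{-2}(\log t)^{-\alpha}$ for large $t$, regularity holds exactly when $\alpha\le2$.

The last result shows that (b) and (c) cannot be extended to all minimizers of all superlinear integrands.

**Theorem 4.** *Let $n\ge3$ and $N\ge2$. There are $g$ with $f\in C^\infty$ and $D^2f\ge2I$, and a continuous local minimizer that is not locally Lipschitz.*

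### Previous results

*Superlinear growth.* Uhlenbeck [20] treated power growth. Gradient bounds under slow or fast growth were proved by Marcellini [15], Marcellini–Papi [16] and Beck–Mingione [2], and with $x$-dependence by Di Marco–Marcellini [11] and De Filippis–Mingione [10]. These results impose quantitative conditions on $g''$. The condition in (c) follows from the hypotheses of [16], by Lemma 3.2 there.

Recently Ok [18] assumed only $1<p\le tg'/g\le q$ and obtained $Du\in L^s_{\rm loc}$ for all finite $s$. He obtained $Du\in L^\infty_{\rm loc}$ when, in addition, $g'(t)/t^{p-1}$ is increasing. Theorem 1(b) needs neither assumption.

*Linear growth.* For $N=1$, Corollary 2 is due to Bombieri–De Giorgi–Miranda [6]; see also Ladyzhenskaya–Ural'tseva [14]. For systems, Bildhauer [5] and Beck–Schmidt [4] proved full interior regularity under ellipticity conditions of the type $g''\gtrsim t^{-\mu}$ with $\mu<3$. At $\mu=3$, the case of $\sqrt{1+|Du|^2}$, the known results are logarithmic gradient integrability [5, 3] and partial regularity. To my knowledge, even $W^{1,1+\varepsilon}_{\rm loc}$ regularity was open in this case for $N\ge2$.

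In the other direction, De Filippis [9] constructed non-Lipschitz minimizers for $(1+|Du|^p)^{1/p}$ with $p>2$. Gmeineder [12] constructed minimizers with jumps for certain non-radial integrands with $\mu>3$. He left open whether radial symmetry forces $W^{1,1}$ regularity [12, Remark 1.3], and Theorem 3 shows that it does not. A different and stronger integral condition governs Lipschitz regularity up to the boundary [1].

We consider only autonomous integrands. The $x$-dependence allowed in [10, 11] is not addressed.

### Method

The equation for $\log|Du|$ may degenerate arbitrarily. Section 3 proves a comparison principle for it whose constants do not depend on $g$. Section 4 uses optimal transport to construct a convex barrier on any set of small "cross-section". Section 5 shows that a dyadic form of $(\star)$ makes the cross-section of some superlevel set of $|Du|$ small.

## 2. Identities

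Call $g$ *regular* if $f\in C^\infty$, $g''>0$ on $[0,\infty)$, and $g''$ is constant for large $t$. For regular $g$, the $W^{1,2}$ solutions of $\operatorname{div}Df(Du)=0$ are smooth, by [20] and Schauder theory. In Sections 2–5, $g$ is regular and $u$ is a smooth solution. Unless stated otherwise, constants depend only on $n$. Repeated indices are summed.

Set
$$w=|Du|,\qquad \varrho=g'(w),\qquad E=\varrho w,\qquad \sigma=Df(Du).$$
With $\sigma_i\in\mathbb R^N$ the columns of $\sigma$, put
$$X_i=\partial_k\sigma_i\cdot\partial_ku,\qquad \mathcal D=\partial_k\sigma_i\cdot\partial_{ik}u\ge0 .$$
The differentiated system gives the classical identity
$$\operatorname{div}X=\mathcal D. \tag{2.1}$$

On $\{w>0\}$ define
$$\nu=\frac{Du}{w},\quad a=\log w,\quad b=\log\varrho,\quad P_{ij}=\nu_i\cdot\nu_j,\quad Q=I-P,\quad Y=QDa+PDb.$$
Then $P\ge0$ and $\operatorname{tr}P=1$, so $0\le P,Q\le I$. We write $|\xi|_P^2=P\xi\cdot\xi$, and similarly for $Q$.

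**Lemma 5.** *On $\{w>0\}$,*
$$X=EY,\qquad \mathcal D=E\,(|D\nu|^2+Da\cdot Db), \tag{2.2}$$
$$|Da|_Q^2\le2|D\nu|^2,\qquad |Db|_P^2\le n|D\nu|^2, \tag{2.3}$$
$$\operatorname{div}P=QDa-PDb,\qquad \operatorname{div}(wQ)=wPDb. \tag{2.4}$$

*Proof.* The symmetry of $D^2u$ and the equation $\operatorname{div}(\varrho\nu)=0$ read
$$(\partial_ka)\nu_i-(\partial_ia)\nu_k=\partial_i\nu_k-\partial_k\nu_i,\qquad (\partial_kb)\nu_k=-\partial_k\nu_k .$$
Squaring and summing gives (2.3). Multiply the first identity by $\nu_k$ and the second by $\nu_i$. Since $\nu_k\cdot\partial_i\nu_k=0$, we get
$$\nu_k\cdot\partial_k\nu_i=(QDa)_i,\qquad \nu_i\cdot\partial_k\nu_k=-(PDb)_i.$$
These give (2.4). Substituting $\sigma=\varrho\nu$ and $Du=w\nu$ in $X$ and $\mathcal D$ gives (2.2). ∎

Since $Db$ is a positive multiple of $Da$, it follows that
$$\begin{gathered}
\mathcal D\ge E|D\nu|^2,\qquad |Y|+|\operatorname{div}P|\le C|D\nu|,\\
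PDb\cdot Da\ge0,\qquad 0\le X\cdot Da\le2\mathcal D,\qquad Y\cdot Db\ge|Db|_P^2 .
\end{gathered} \tag{2.5}$$
In particular $|X|^2\le CE\mathcal D$ everywhere. Testing (2.1) with $\zeta^2$ gives a Caccioppoli inequality whose constant is independent of $g$ (compare [18]):
$$\int\zeta^2\mathcal D\le C\int E|D\zeta|^2\qquad(\zeta\in C_c^\infty). \tag{2.6}$$

## 3. A comparison principle independent of $g$

**Proposition 6.** *There is $p=p(n)\ge1$ with the following property. Let $O$ be a bounded open subset of the domain of $u$, let $\phi\in C^\infty(O)$ and $L\ge1$. Put $v=a-\phi$, with $v=-\infty$ where $w=0$, and $A=\{x\in O:v>0\}$. Assume:*

1. *$v\le1$ and $|D\phi|\le L$ in $O$, and $B_{1/L}(x)\subset O$ for all $x\in A$;*
2. *$Q:D^2\phi\le\frac14|D\phi|_Q^2-1$ in $A$;*
3. *$\int_AE\le(2L)^{-p}\inf_AE$.*

*Then $v\le\frac12$ in $O$.*

*Proof.* We may assume $A\neq\emptyset$ and, multiplying $g$ by a constant, that $\inf_AE=1$. Let $d\mu=E\,dx$ and $A_k=\{v>k\}$. Then $|A_k|\le\mu(A_k)\le1$ for $k\ge0$.

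Fix $0\le k<h\le\frac12$. Put $\tau=(h-k)/3$, $k_i=k+i\tau$ and $m=\mu(A_k)$. The symbol $\lesssim$ means inequality up to a factor $(L/\tau)^{C(n)}$. We shall prove
$$\mu(A_h)\lesssim m^{1+\gamma},\qquad\gamma=\frac1{6n}. \tag{3.1}$$
For $m_j=\mu(A_{1/2-2^{-j-1}})$ this gives $m_{j+1}\le(2L)^C2^{Cj}m_j^{1+\gamma}$. By De Giorgi's iteration lemma, $m_j\to0$ if $m_0\le(2L)^{-p}$ with $p$ large, which proves the proposition. In proving (3.1) we may assume $m>0$.

For a level $\ell\ge0$ define $\Phi=(v-\ell)_+^2$ and
$$z=\frac1\varrho\int_0^w(\log t-\phi-\ell)_+^2\,g''(t)\,dt,\qquad y=\frac2\varrho\int_0^w(\log t-\phi-\ell)_+\,g''(t)\,dt.$$
These functions vanish outside $A_\ell$, and $\Phi,z\in C^1_c(O)$. The measure $g''(t)\,dt/\varrho$ is a probability measure on $[0,w]$. Hence
$$0\le z\le\Phi\le1,\qquad 0\le y\le2\sqrt z.$$
Differentiation gives
$$Dz=(\Phi-z)Db-yD\phi,\qquad D\big(\varrho(\Phi-z)\big)=\varrho\,(D\Phi+yD\phi). \tag{3.2}$$

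**Step 1: energy.** Test (2.1) with $\Phi$ at the level $\ell=k$. By (2.5), $Y\cdot Dv\ge-CL|D\nu|$, so
$$\int\Phi|D\nu|^2d\mu\le CL\int\sqrt\Phi\,|D\nu|\,d\mu .$$
By the Cauchy–Schwarz inequality,
$$\int_{A_{k_1}}\big(|D\nu|^2+|D\nu|\big)\,d\mu\lesssim m. \tag{3.3}$$

**Step 2: a Poincaré inequality.** Define $r$ by $|B_r|=4e^2m/\tau$. If $Lr>\tau/4$, then $1\lesssim m$ and (3.1) is trivial. So assume $Lr\le\tau/4$.

Let $x\in A_{k_1}$. By assumption 1, $w\le e^2w(x)$ in $B_r(x)$, and
$$w\le e^{-3\tau/4}w(x)\le(1-\tau/2)\,w(x)\quad\text{in }B_r(x)\setminus A_k.$$
Let $u_r(x)$ be the mean of $u$ over $B_r(x)$. Since $|A_k|\le m$, we have on $A_{k_1}$
$$|Du_r|\le(1-\tau/4)\,w,\qquad |u-u_r|\le e^2rw.$$

Let $\psi\ge0$ be a $C^1$ function vanishing outside $A_{k_1}$. Test $\operatorname{div}\sigma=0$ with $\psi\,(u-u_r)$. Since $|\sigma D\psi|=\varrho|D\psi|_P$, we obtain $\frac\tau4\int\psi\,d\mu\le e^2r\int|D\psi|_P\,d\mu$. Thus
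$$\int\psi\,d\mu\lesssim m^{1/n}\int|D\psi|_P\,d\mu. \tag{3.4}$$

**Step 3: an improved bound for $|Db|_P$.** Take $\ell=k_1$. By (3.2) and (2.3), $|Dz|_P\le C|D\nu|+2L$. So (3.3) and (3.4) give
$$\int z\,d\mu\lesssim m^{1+1/n}. \tag{3.5}$$

Test (2.1) with $\min\{z,\delta\}$, where $\delta=\frac12\tau^2m^{2/(3n)}$. This gives $\int_{\{z<\delta\}}Y\cdot Dz\,d\mu\le0$. By (3.2), (2.5) and (3.3),
$$\int_{\{z<\delta\}}(\Phi-z)|Db|_P^2\,d\mu\le CL\sqrt\delta\int_{A_{k_1}}|D\nu|\,d\mu\lesssim\sqrt\delta\,m .$$
On $A_{k_2}\cap\{z<\delta\}$ we have $\Phi-z\ge\tau^2/2$. On the other hand, $\mu(\{z\ge\delta\})\lesssim m^{1+1/n}/\delta$ by (3.5). Apply Cauchy–Schwarz on each of these two sets, using (2.3) and (3.3) on the second. The result is
$$\mathcal I:=\int_{A_{k_2}}|Db|_P\,d\mu\lesssim\delta^{1/4}m+\delta^{-1/2}m^{1+1/(2n)}\lesssim m^{1+\gamma}. \tag{3.6}$$

**Step 4: use of assumption 2.** Now take $\ell=k_2$. Since $z$ decreases with $\ell$, (3.5) remains true, and so $\int y\,d\mu\lesssim m^{1+1/(2n)}$.

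Testing (2.1) with $\Phi$ gives $\int(\Phi|D\nu|^2+Y\cdot D\Phi)\,d\mu\le0$. By (2.3) and (2.5), on $A_{k_2}$ we have
$$|D\nu|^2\ge\tfrac14|D\phi|_Q^2-\tfrac12|Dv|_Q^2,$$
$$Y\cdot D\Phi\ge2\sqrt\Phi\,|Dv|_Q^2+QD\phi\cdot D\Phi-2L|Db|_P .$$
Since $\Phi\le\sqrt\Phi$, it follows that
$$\int\Big(\tfrac14\Phi|D\phi|_Q^2+QD\phi\cdot D\Phi\Big)d\mu\le2L\mathcal I.$$
Use the second identity in (3.2), integrate by parts, and apply (2.4):
$$\int QD\phi\cdot D\Phi\,d\mu=-\int(\Phi-z)\big(Q:D^2\phi+PDb\cdot D\phi\big)\,d\mu-\int y|D\phi|_Q^2\,d\mu .$$
Therefore
$$\int(\Phi-z)\Big(\tfrac14|D\phi|_Q^2-Q:D^2\phi\Big)d\mu\le3L\mathcal I+L^2\int y\,d\mu\lesssim m^{1+\gamma}.$$
By assumption 2 and (3.5), $\int\Phi\,d\mu\lesssim m^{1+\gamma}$. Since $\Phi\ge\tau^2$ on $A_h$, this proves (3.1). ∎

## 4. A convex barrier

We use the following theorem of Brenier [7] and McCann [17]. Let $\rho$ be a compactly supported probability density on $\mathbb R^n$. Then there is a convex 1-Lipschitz function $\omega$ on $\mathbb R^n$ whose gradient pushes $\rho\,dx$ to the normalized Lebesgue measure on $B_1$. The density $H$ of the absolutely continuous part of the measure $D^2\omega\ge0$ satisfies $\det H=|B_1|\rho$ a.e. on $\{\rho>0\}$.

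The idea of pairing this Hessian with a matrix field of controlled divergence appears in Serre's work [19].

**Lemma 7.** *There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Let $U\subset\mathbb R^n$ be open. Let $S$ be a compactly supported Lipschitz field of positive semidefinite symmetric matrices, with $\operatorname{tr}S=1$ on $U$. Suppose that*
$$|U|+\int|\operatorname{div}S|\le\varepsilon_0.$$
*Then for every compact $K\subset U$ there is a smooth convex $\omega$ on $\mathbb R^n$ with $|D\omega|\le1$ and $(I-S):D^2\omega\ge8n$ on $K$.*

*Proof.* Put $\Lambda=8n$ and suppose that there is no such $\omega$. The functions $(I-S):D^2\omega$, with $\omega$ smooth, convex and 1-Lipschitz, form a convex subset of $C(K)$. It is disjoint from the open convex set $\{h:\min_K h>\Lambda\}$. By the Hahn–Banach theorem there is a probability measure $\pi$ on $K$ with
$$\int(I-S):D^2\omega\,d\pi\le\Lambda\qquad\text{for all such }\omega. \tag{4.1}$$

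Let $\theta$ be an even mollifier. Write $\rho=\theta*\pi$ and $\theta*(S\pi)=\rho\tilde S$. If the support of $\theta$ is small, then $\operatorname{supp}\rho\subset U$, and on $\{\rho>0\}$ we have $\tilde S\ge0$, $\operatorname{tr}\tilde S=1$ and $|\tilde S-S|\le\frac12$.

Take $\omega$ and $H$ from the theorem above, and apply (4.1) to $\theta*\omega$. This gives $\int\rho\,(I-\tilde S):H\,dx\le\Lambda$. Hence the set
$$Z=\{\rho>0,\ (I-\tilde S):H\le2\Lambda\}$$
satisfies $\int_Z\rho\ge\frac12$.

The quantity $(I-\tilde S):H$ is at least the sum of the $n-1$ smallest eigenvalues of $H$. So on $Z$,
$$\det H\le(2\Lambda)^{n-1}\operatorname{tr}H,\qquad\operatorname{tr}H\le2\Lambda+S:H+\tfrac12\operatorname{tr}H .$$
Moreover,
$$\int S:H\,dx\le\int S:d(D^2\omega)=-\int\operatorname{div}S\cdot D\omega\,dx\le\varepsilon_0.$$
Consequently
$$\tfrac12|B_1|\le\int_Z\det H\le(2\Lambda)^{n-1}(4\Lambda+2)\,\varepsilon_0,$$
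which is false for small $\varepsilon_0$. ∎

## 5. The a priori estimate

For any $g$ with $g'(1)>0$, and integers $j\ge0$, put
$$\Delta_j=\log\frac{g'(2^{j+1})}{g'(2^j)},\qquad\ell_j=2^j\sqrt{\Delta_j}.$$

**Proposition 8.** *There are $C_0,C_1\ge2$, depending only on $n$, with the following property. Let $g$ be regular with $g'(1)\ge\frac12$. Let $u$ be a smooth solution in $B_3$ with $\int_{B_3}E\le\mathcal E$, where $\mathcal E\ge1$. If the integer $J$ satisfies*
$$\sum_{j<J,\ \,2^j\ge C_0\mathcal E}\ell_j>C_0\,\mathcal E, \tag{5.1}$$
*then $|Du(0)|\le C_12^J$.*

*Proof.* Note that $E\ge w/2$ where $w\ge1$, and that $\mathcal E\le2^J$.

**Step 1: a superlevel set of small cross-section.** Fix a cutoff $\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. By (2.6), the measure $\mathfrak m=(\zeta^2\mathcal D+E)\,dx$ has mass at most $C\mathcal E$ on $B_3$.

For $j\ge1$ define Lipschitz functions $\kappa_j,\psi_j$ by truncating
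$$\frac{a-\log2^{j-1}}{\log2}\qquad\text{and}\qquad\frac{b-\log g'(2^j)}{\Delta_j},$$
respectively, to the interval $[0,1]$; both are zero where $w=0$. Then $0\le\kappa_j-\psi_j\le1$, and this difference vanishes outside $T_j=\{2^{j-1}<w<2^{j+1}\}$.

Test (2.1) with $\zeta^2(\kappa_j-\psi_j)$. By (2.5),
$$\begin{aligned}
\Delta_j\int\zeta^2E|D\psi_j|_P^2&\le\int\zeta^2X\cdot D\psi_j\\
&=\int\zeta^2X\cdot D\kappa_j+\int(\kappa_j-\psi_j)\big(\zeta^2\mathcal D+2\zeta X\cdot D\zeta\big)\le C\,\mathfrak m(T_j).
\end{aligned}$$
Also $\int_{T_j}E^{-1}\le C4^{-j}\mathfrak m(T_j)$. By Cauchy–Schwarz,
$$\ell_j\int\zeta^2|D\psi_j|_P\le C\,\mathfrak m(T_j).$$
The right-hand sides sum to at most $C\mathcal E$. So (5.1) yields an index $j<J$ with $2^j\ge C_0\mathcal E$ and $\int\zeta^2|D\psi_j|_P\le C/C_0$.

Let $S=\zeta^2\psi_jP$ and $U=B_2\cap\{w>2^J\}$. Then $S=P$ on $U$, and
$$|U|+\int|\operatorname{div}S|\le\frac C{C_0}+C\int_{\{w>2^j\}}\big(1+\zeta^2|D\nu|^2\big)\le\frac C{C_0}+C2^{-j}\mathcal E\le\frac{C}{C_0}.$$
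Fix $C_0$ so large that Lemma 7 applies. We obtain $\omega$, normalized by $\omega(0)=0$, for the set $K=\overline B_1\cap\{w\ge2^{J+1}\}$. Put
$$\eta=\tfrac12-|x|^2+\tfrac14\omega.$$
Then $\eta(0)=\frac12$ and $\eta<0$ on $\partial B_1$. On $\overline B_1$ we have $\eta<1$ and $|D\eta|\le3$. Finally,
$$Q:D^2\eta\ge1\quad\text{on }K. \tag{5.2}$$

**Step 2: localization.** The function $\eta$ plays the role of Korevaar's cutoff [13]. Let $s=\max\{p,10\}$, and assume $w(0)>0$. Let $x_0$ maximize $\eta_+^sw$ on $\overline B_1$, and put $d=\eta(x_0)$ and $M=w(x_0)$. Since $w(0)\le2^sd^sM$, it suffices to prove $d^sM\le C2^J$. We may therefore assume $M\ge500\cdot2^J$.

On $B_1\cap\{\eta>d/2\}$ put
$$\Sigma=\max\,(\eta-d/2)^4w,\qquad\phi=\log\Sigma-1-4\log(\eta-d/2).$$
Then $\Sigma\ge(d/2)^4M$, and $v=a-\phi$ has maximum exactly $1$. On $A=\{v>0\}$,
$$e^{-1}(d/2)^4M<(\eta-d/2)^4w,\qquad w\le(d/\eta)^sM\le2^sM .$$
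These inequalities have three consequences on $A$:

* $\eta-d/2\ge2cd$ for some $c=c(n)\in(0,1)$;
* $(\eta/d)^{s-4}<16e$, so $\eta<2d$;
* hence $w\ge M/(81e)\ge M/250$, and so $A\subset K$.

Let $O=B_1\cap\{\eta>d/2+cd\}$ and $L=12/(cd)$. Assumption 1 of Proposition 6 holds. Assumption 2 follows from (5.2), because
$$Q:D^2\phi=\tfrac14|D\phi|_Q^2-\frac{4\,Q:D^2\eta}{\eta-d/2}.$$
Since $\max v=1$, assumption 3 must fail. As $\inf_AE\ge M/500$, we get $\mathcal E\ge(cd/24)^pM/500$. Thus $d^sM\le d^pM\le C\mathcal E\le C2^J$. ∎

## 6. Proof of Theorem 1 and Corollary 2

The following lemma is needed only for case (c).

**Lemma 9.** *Let $g$ be regular with $tg'(t)\le K(1+g(t))^q$, where $1\le q<\frac n{n-1}$. For a smooth solution in $B_5$, $\int_{B_4}E$ is bounded in terms of $n,q,K$ and an upper bound for $\int_{B_5}g(w)$.*

*Proof.* Serre's inequality [19] states that
$$\int(\det T)^{1/(n-1)}\le C\Big(\int|\operatorname{div}T|\Big)^{n/(n-1)}$$
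for smooth compactly supported fields $T$ of positive semidefinite symmetric matrices.

Put $G=g(w)$ and $S=GQ+(E-G)P\ge0$. This field extends smoothly by zero to $\{w=0\}$. Since $DG=E\,Da$ and $D(E-G)=E\,Db$, we have $\operatorname{div}S=X+(E-2G)\operatorname{div}P$. So $|\operatorname{div}S|^2\le CE\mathcal D$.

Where $E\ge2G$ we have $S\ge GI$ and $\operatorname{tr}S\ge E$, so $\det S\ge G^{n-1}E/n$. Apply Serre's inequality to $\zeta^2S$ and use (2.6). For $4\le r<R\le\frac92$,
$$\int_{B_r\cap\{E\ge2G\}}GE^{1/(n-1)}\le C\Big(\frac1{R-r}\int_{B_R}E\Big)^{n/(n-1)}.$$

Let $\vartheta=(n-1)(1-1/q)$, and allow $C$ to depend on $q$ and $K$. Where $G\le1$ we have $E\le C$. Where $G\ge1$ we have $E^{1/q}\le CG$, and so $E\le CG^{1-\vartheta}(GE^{1/(n-1)})^\vartheta$. Hölder's inequality gives
$$\int_{B_r}E\le C\int_{B_5}(1+G)+C\Big(\int_{B_5}G\Big)^{1-\vartheta}\Big(\frac1{R-r}\int_{B_R}E\Big)^{n(1-1/q)} .$$
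The last exponent is less than $1$. Young's inequality and the standard iteration over radii finish the proof. ∎

### Normalization

Replace $g(t)$ by $\alpha g(\beta t)$ and $u$ by $u/\beta$, for suitable $\alpha,\beta>0$. We may then assume that $g'(1)>\frac12$ and $g'(\infty)\in\{1,\infty\}$. By translation and the scaling $u(Rx)/R$, it suffices to bound $Du$ on $B_1$ when $\overline B_5\subset\Omega$.

Condition $(\star)$ implies
$$\sum_j\ell_j=\infty. \tag{6.1}$$
Indeed, if this sum is finite, then $\sum\Delta_j<\infty$. So $g'(\infty)=1$ and $1-g'(2^j)\le\sum_{i\ge j}\Delta_i$. Hence
$$\int_1^\infty\sqrt{1-g'}\le\sum_j2^j\sum_{i\ge j}\sqrt{\Delta_i}\le2\sum_i\ell_i<\infty .$$

### Regularization of $g$

For small $\delta>0$ put
$$T_\delta=\min\{g'(1/\delta),\delta^{-1/2}\},\qquad \hat g(t)=\int_0^{|t|}\min\{g',T_\delta\}.$$
Let $\theta_\delta$ be an even mollifier supported in $(-\delta,\delta)$, and define
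$$g_\delta(t)=(\theta_\delta*\hat g)(t)-(\theta_\delta*\hat g)(0)+\tfrac\delta2t^2,\qquad f_\delta=g_\delta(|\cdot|).$$
Then $g_\delta$ is regular and $|g_\delta-\hat g-\frac\delta2t^2|\le\sqrt\delta$. As $\delta\to0$, $g_\delta\to g$ locally uniformly and $g_\delta'\to g'$ at every point of $(0,\infty)$. In each case we need one more fact.

* In (a), $g\le g_\delta+\sqrt\delta$. This holds because $\hat g=g$ on $[0,1/\delta]$, and $\delta t\ge g'(t)$ for larger $t$.
* In (b), the convex conjugates satisfy $f_\delta^*\to f^*$ locally uniformly, by superlinearity.
* In (c), $tg_\delta'\le K'(1+g_\delta)^q$ with $K'$ independent of $\delta$. Indeed, $t\hat g'-\hat g$ is constant where $\hat g'=T_\delta$, so $t\hat g'\le(K+1)(1+\hat g)^q$. Now use $g_\delta'(t)\le\hat g'(t+\delta)+\delta t$ and $\hat g(t+\delta)\le\hat g(t)+1$.

### Approximation of $u$

Let $u_i$ be mollifications of $u$ at scales tending to zero. We shall find $\delta_i\to0$, a number $\mathcal E\ge1$, and smooth solutions $v_i$ in $B_4$ for the integrands $f_i=f_{\delta_i}$, such that
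$$\int_{B_4}Df_i(Dv_i)\cdot Dv_i\le\mathcal E,\qquad\int_{B_4}\beta_i\to0, \tag{6.2}$$
where
$$\beta_i=f_i(Du_i)-f_i(Dv_i)-Df_i(Dv_i)\cdot(Du_i-Dv_i)\ge0.$$

In cases (a) and (b) we first prove the following claim. There are a ball $B$ with $B_4\subset B\subset B_5$, a constant $\mathcal E_0$, and positive numbers $\delta_i,\varepsilon_i\to0$ such that
$$\int_B\big(f_i(Du_i)-f_i(Dv)\big)\le\varepsilon_i+(1-\lambda)\mathcal E_0 \tag{6.3}$$
for all $0<\lambda<1$ and all $v\in\lambda u_i+W^{1,2}_0(B)$.

*Proof of (6.3) in case (a).* Choose $B$ with $|Du|(\partial B)=0$, and assume that $u$ has mean zero on $B$. Then $u_i\to u$ strictly in $BV(B)$, so the traces converge in $L^1(\partial B)$. By Jensen's inequality, $\int_Bf_i(Du_i)\le\mathcal F(u,B)+o(1)$ if $\delta_i\to0$ fast enough.

Extend $v$ by $u$ outside $B$. Minimality gives
$$\mathcal F(u,B)\le\int_Bf(Dv)+\int_{\partial B}|\lambda u_i-u|\le\int_Bf_i(Dv)+o(1)+(1-\lambda)\int_{\partial B}|u| .$$
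By the trace and Poincaré inequalities, (6.3) holds with $\mathcal E_0=C|Du|(B_5)$.

*Proof of (6.3) in case (b).* Take $B=B_5$. Let $\sigma^i$ and $E_i$ be the mollifications of $\sigma$ and of $E:=\sigma\cdot Du=f(Du)+f^*(\sigma)$. By the Fenchel and Jensen inequalities,
$$|\sigma^i\cdot Du_i|\le f(Du_i)+f^*(\sigma^i)\le E_i .$$
So Vitali's theorem gives $\sigma^i\cdot Du_i\to E$ in $L^1(B)$. Since $\operatorname{div}\sigma^i=0$,
$$\int_Bf_i(Dv)\ge\int_B\big(\lambda\,\sigma^i\cdot Du_i-f_i^*(\sigma^i)\big).$$
If $\delta_i\to0$ fast enough, then $\int_B(f_i(Du_i)+f_i^*(\sigma^i))\le\int_BE+o(1)$. This proves (6.3) with $\mathcal E_0=\int_BE$.

*Proof of (6.2) in cases (a) and (b).* Take $\lambda_i=1-\varepsilon_i$, and let $v_i$ minimize $\int_Bf_i(Dv)$ in $\lambda_iu_i+W_0^{1,2}(B)$. (Multiples of the boundary datum are used to control the stress in [8] as well.) Testing the equation of $v_i$ with $v_i-\lambda_iu_i$ turns (6.3) into
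$$\int_B\beta_i+\frac{\varepsilon_i}{\lambda_i}\int_BDf_i(Dv_i)\cdot Dv_i\le\varepsilon_i(1+\mathcal E_0).$$
This gives (6.2) with $\mathcal E=1+\mathcal E_0$.

*Proof of (6.2) in case (c).* Take $B=B_5$, and choose $\delta_i$ so that $\int_Bf_i(Du_i)\le\int_Bf(Du)+o(1)$. Let $v_i$ minimize $\int_Bf_i(Dv)$ in $u_i+W^{1,2}_0(B)$. Lemma 9 gives the first bound in (6.2).

For each fixed $T$ and all large $i$, we have $g_{\delta_i}(t)\ge\int_0^t\min\{g',T\}-\sqrt{\delta_i}$. So $(Dv_i)$ is equi-integrable, and a subsequence of $(v_i)$ converges weakly to some $v\in u+W^{1,1}_0(B)$. Use lower semicontinuity for fixed $T$, let $T\to\infty$, and then use the minimality of $u$:
$$\liminf\int_Bf_i(Dv_i)\ge\int_Bf(Dv)\ge\int_Bf(Du).$$
Hence $\int_B\beta_i=\int_B(f_i(Du_i)-f_i(Dv_i))\to0$.

### Conclusion of the proof of Theorem 1

By (6.1), there is $J$ such that (5.1) holds for $g$. It then holds for $g_i=g_{\delta_i}$ when $i$ is large. Proposition 8, applied on the balls $B_3(x)$ with $x\in B_1$, gives
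$$|Dv_i|\le M:=C_12^J\quad\text{on }B_1.$$
By $(\star)$ there is $M'>M$ with $g'(M')>g'(M)$. On $B_1$, with $t=|Du_i|$ and $s=|Dv_i|$,
$$\beta_i\ge g_i(t)-g_i(s)-g_i'(s)(t-s)\ge\big(g_i'(M')-g_i'(M)\big)(t-M')_+ .$$
So $\int_{B_1}(|Du_i|-M')_+\to0$. Hence $u$ is Lipschitz on $B_1$, and
$$\|Du\|_{L^\infty(B_1)}\le M'\qquad\text{whenever}\quad g'(M')>g'(C_12^J). \tag{6.4}$$

It remains to prove the last sentence of (b). Let $u$ be a local minimizer with $g(\lambda|Du|)\in L^1(B)$ on a ball $B\Subset\Omega$. Then $g'_+(|Du|)(1+|Du|)$ and $g(|Du|+1)$ are integrable on $B$, where $g'_+$ is the right derivative.

Write $f'(Du;\xi)$ for the directional derivative. The sublinear functional $\xi\mapsto\int_Bf'(Du;\xi)$ on $L^\infty(B)$ is nonnegative on gradients of test functions. By Hahn–Banach it dominates a linear functional that vanishes on these gradients. That functional is bounded by $\int_B g'_+(|Du|)|\xi|$, so it is represented by some $\sigma\in L^1(B)$. Then $\operatorname{div}\sigma=0$, $\sigma\in\partial f(Du)$ a.e., and $\sigma\cdot Du\in L^1(B)$. ∎

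**Proof of Corollary 2.** For $g(t)=\sqrt{1+t^2}-1$,
$$\Delta_j=\tfrac12\log\Big(1+\frac3{1+4^{j+1}}\Big),$$
so $\ell_j\ge c>0$. We can therefore take $J\le C\mathcal E$, and (6.4) gives
$$\|Du\|_{L^\infty(B_1)}\le\exp\big(C(1+|Du|(B_5))\big).$$
Being locally Lipschitz, $u$ solves the Euler–Lagrange system. Locally it also solves the system of a regular integrand, obtained by changing $g$ for large $t$. So $u$ is smooth, and it is analytic by the classical theorem for analytic elliptic systems.

By scaling, let $B_R(x_0)=B_{10}$. Test the system with $\zeta\,(u-u(0))$, where $\zeta$ is a cutoff equal to $1$ on $B_5$. Since $|\sigma|\le1$ and $E\ge w-1$, we get $\int_{B_5}w\le C(1+\operatorname{osc}_{B_{10}}u)$. ∎

## 7. Proof of Theorem 3

A local minimizer of finite energy on $D$ remains a local minimizer on $D\times(0,1)^k$, and also after zero components are appended. To see this, discard the extra components of a competitor, average over the extra variables, and use Jensen's inequality. So we may take $n=2$ and $N=1$, with coordinates $(x,y)$. Since $(\star)$ fails, we may assume $g'(\infty)=1$.

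As in De Filippis [9], we use planar duality and a stream function whose gradient has length one along a segment. Since $g$ is arbitrary, we work with a function that is a dual supersolution for all $g$ simultaneously.

**Step 1: the supersolution.** Let $h=y-\frac12x^2e^{4y}$. Then
$$|Dh|^2=1-x^2\big(4e^{4y}-e^{8y}-4x^2e^{8y}\big).$$
As $(x,y)\to0$,
$$Dh\cdot D|Dh|^2=x^2(-2+o(1)),\qquad\operatorname{div}\frac{Dh}{|Dh|}=-1+o(1).$$
So on the closure of a small square $D=(-r,r)^2$, both quantities are nonpositive and $\frac12\le|Dh|\le1-x^2$.

In this section let $f_\varepsilon(\xi)=f(\xi)+\frac\varepsilon2|\xi|^2$, for $0<\varepsilon<1$. The conjugate $f_\varepsilon^*$ has quadratic growth, and its gradient is
$$A_\varepsilon(\xi)=\gamma_\varepsilon(|\xi|)\frac\xi{|\xi|},\qquad\gamma_\varepsilon(s)=\big|\{t>0:g'(t)+\varepsilon t<s\}\big| .$$
The function $\gamma_\varepsilon$ is Lipschitz and nondecreasing. Hence $V_\varepsilon=A_\varepsilon(Dh)$ is Lipschitz and $\operatorname{div}V_\varepsilon\le0$ in $D$.

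Define $\gamma_0$ by the same formula with $\varepsilon=0$. Then $|V_\varepsilon|\le\gamma_0(1-x^2)$, and Fubini's theorem gives
$$\int_0^1\gamma_0(1-x^2)\,dx=\int_0^\infty\sqrt{1-g'(t)}\,dt<\infty .$$
So $\int_{\partial D}|V_\varepsilon|\le K$, with $K$ independent of $\varepsilon$. Since the divergence has a sign, also $\int_D|\operatorname{div}V_\varepsilon|\le K$. Therefore
$$\Big|\int_DV_\varepsilon\cdot D\varphi\Big|\le2K\|\varphi\|_\infty\qquad\big(\varphi\in W^{1,2}(D)\cap L^\infty(D)\big). \tag{7.1}$$

**Step 2: a uniform energy bound.** Let $h_\varepsilon$ minimize $\int_Df_\varepsilon^*(Dv)$ in $(1-\varepsilon)h+W_0^{1,2}(D)$. Then $\operatorname{div}A_\varepsilon(Dh_\varepsilon)=0$.

Let $\varphi$ be $(h-h_\varepsilon)/\varepsilon$ truncated at $\pm\|h\|_\infty$. Then $\varphi=h$ on $\partial D$. By the equation, the monotonicity of $A_\varepsilon$, and (7.1),
$$\begin{aligned}
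\int_DA_\varepsilon(Dh_\varepsilon)\cdot Dh_\varepsilon&=(1-\varepsilon)\int_DA_\varepsilon(Dh_\varepsilon)\cdot D\varphi\\
&\le(1-\varepsilon)\int_DV_\varepsilon\cdot D\varphi\le2K\|h\|_\infty .
\end{aligned}$$

Let $\mathcal R(\xi_1,\xi_2)=(\xi_2,-\xi_1)$. There is $u_\varepsilon\in W^{1,2}(D)$ of mean zero with $Du_\varepsilon=\mathcal RA_\varepsilon(Dh_\varepsilon)$. The field $\sigma_\varepsilon=\mathcal RDh_\varepsilon$ belongs to $\partial f_\varepsilon(Du_\varepsilon)$. So
$$\int_D f(Du_\varepsilon)\le\int_D\sigma_\varepsilon\cdot Du_\varepsilon\le2K\|h\|_\infty.$$
Along a sequence $\varepsilon\to0$, $u_\varepsilon$ converges weakly* in $BV(D)$ to some $u$.

**Step 3: a minimizer with a jump.** Put $\sigma_0=\mathcal RDh$ and
$$\mathcal G(\psi)=\mathcal F(\psi,D)-\int_D\sigma_0\cdot dD\psi\qquad(\psi\in BV(D)).$$
The integrand $f(\xi)-\sigma_0\cdot\xi$ is continuous and convex in $\xi$, and it is bounded below by $-\int_0^\infty(1-g')>-\infty$. Hence $\mathcal G$ is weakly* lower semicontinuous.

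The field $\sigma_\varepsilon-(1-\varepsilon)\sigma_0$ is the rotated gradient of a function in $W_0^{1,2}(D)$, so it is orthogonal to all gradients. For $\psi\in C^\infty(\overline D)$, convexity therefore gives
$$\int_D\big(f_\varepsilon(D\psi)-f_\varepsilon(Du_\varepsilon)\big)\ge(1-\varepsilon)\int_D\sigma_0\cdot D(\psi-u_\varepsilon).$$
Letting $\varepsilon\to0$ yields $\mathcal G(u)\le\mathcal G(\psi)$. By dilation and mollification, this extends to all $\psi\in BV(D)$.

On $\{x=0\}$ we have $\sigma_0=(1,0)$. So $\mathcal G(u+1_{\{x>0\}})\le\mathcal G(u)$, and both $u$ and $u+1_{\{x>0\}}$ minimize $\mathcal G$. Since $\operatorname{div}\sigma_0=0$, both are local minimizers of $\mathcal F$. At least one of them jumps on a subset of $\{x=0\}$ of positive length. ∎

## 8. Proof of Theorem 4

As in Section 7, we may take $n=3$ and $N=2$. Identify $\mathbb R^2$ with $\mathbb C$. Use coordinates $(z,y)$, with $z=re^{i\vartheta}$, on $\Omega=\{|z|<1\}\times(-1,1)$.

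**Step 1: a rigid planar map.** For an integer $k\ge3$ let
$$U_k(z)=\frac{re^{ik\vartheta}}{\sqrt{1+k^2}}.$$
Then $|DU_k|=1$ and $\operatorname{div}(r^{k^2-1}DU_k)=0$. Let $U$ be a Lipschitz map on the unit disc with $|DU|\le1$ and $U=U_k$ on the boundary. Then
$$\int r^{k^2-1}|DU-DU_k|^2=\int r^{k^2-1}\big(|DU|^2-1\big)\le0 .$$
Hence $U=U_k$.

**Step 2: a thin extension.** Put $\tau=ky/(2r)$. Let $V_k(z,y)=U_k(z)\cos\tau$ where $|\tau|\le\pi/2$, and $V_k=0$ elsewhere. In the first region,
$$(1+k^2)|DV_k|^2=(\cos\tau+\tau\sin\tau)^2+k^2-\tfrac34k^2\sin^2\tau .$$
The first term on the right is at most $(1+\frac\pi2\sin^2\tau)^2\le1+6\sin^2\tau$. Since $k\ge3$, we get $|DV_k|\le1$. On $\Omega$, the map $V_k$ is supported in $\{|y|\le\pi/k\}$.

**Step 3: the integrand.** Fix a smooth convex function $\chi$ that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. We take
$$g(t)=t^2+t^4+\sum_{j\ge1}\Lambda_j\,\chi(t-j),$$
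choosing integers $k_j$ and numbers $\Lambda_j>0$ inductively. The value $g(j)$ depends only on $\Lambda_1,\dots,\Lambda_{j-1}$. Choose $k_j$ so large that
$$\pi/k_j<2^{-j-2},\qquad 2\pi^2g(j)/k_j\le2^{-j}.$$
The tangential derivative of $U_{k_j}$ along circles centred at $0$ has norm greater than $\frac12$. So there are points $z_j,z_j'$ of modulus $2^{-j}$ with $|U_{k_j}(z_j)-U_{k_j}(z_j')|>\frac12|z_j-z_j'|$.

Recall that $W^{1,4}(\Omega)$ embeds compactly in $C(\overline\Omega)$. We claim that the following holds if $\Lambda_j$ is large. Every $v\in W^{1,4}(\Omega;\mathbb C)$ with
$$\int_\Omega\big(|Dv|^4+\Lambda_j\chi(|Dv|-j)\big)\le1,\qquad v(z,2^{-j})=jU_{k_j}(z)\ \text{ for }|z|=1,$$
satisfies
$$|v(z_j,2^{-j})-v(z_j',2^{-j})|>\tfrac j2|z_j-z_j'| . \tag{8.1}$$
Otherwise, take counterexamples with $\Lambda_j\to\infty$. A subsequence converges uniformly, and weakly in $W^{1,4}$, to a map $v$ with $|Dv|\le j$. By Step 1, $v(\cdot,2^{-j})=jU_{k_j}$, which contradicts the failure of (8.1). Fix such a $\Lambda_j$.

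**Step 4: the minimizer.** Let
$$u_0(z,y)=\sum_{j\ge1}j\,V_{k_j}(z,y-2^{-j}).$$
The terms have disjoint supports. Hence $u_0\in W^{1,4}(\Omega)$ and $\int_\Omega g(|Du_0|)\le1$. Let $u$ minimize $\int_\Omega g(|Dv|)$ in $u_0+W_0^{1,4}(\Omega)$. It is a continuous local minimizer, its energy is at most $1$, and it equals $u_0$ on $\partial\Omega$. So it satisfies (8.1) for every $j$, and it is not Lipschitz in any neighbourhood of the origin. ∎
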